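# Variance Reduction without Condition Numbers: Convex Finite Sums in Õ(√n) Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Variance reduced methods such as SAGA and Prox-SVRG converge linearly, but they need smooth terms and their speed is set by a condition number. For a sum of $m$ arbitrary convex functions of $n$ variables, the standard high accuracy guarantee is that of cutting-plane methods, which make $O(n\log(1/\varepsilon))$ passes over the data. In this paper we show that variance reduction improves this guarantee by a polynomial factor, with no smoothness, strong convexity or non-degeneracy assumption. Up to logarithmic factors, we prove that: (i) $m\sqrt n+\mathrm{poly}(n)$ subgradient queries suffice, and the accuracy enters only through $\log(1/\varepsilon)$; (ii) $mn^{1/3}+\mathrm{poly}(n/\varepsilon)$ queries suffice; (iii) every randomised method needs $mn^{1/3}$ queries once $\varepsilon\le n^{-1/3}$ and $m\ge n$. For large $m$ and polynomial accuracy, the optimal number of passes is therefore the cube root of the dimension. Consequences for ill-conditioned problems, identified manifolds and sums of submodular functions are discussed.

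## 1 Introduction

### 1.1 Non-smooth finite sums

We study the problem
$$
\min_{x\in\mathbb R^n}\ \Phi(x):=R(x)+F(x),\qquad F(x):=\frac1m\sum_{i=1}^m f_i(x),\tag{$\mathcal P$}
$$
when the number of terms $m\ge2$ is much larger than the dimension $n$. Our assumptions are the following, for known constants $D,G>0$:

- **(A.1)** $R$ is a known proper, convex and lower semi-continuous function, whose domain lies in the ball of radius $D$ about the origin;
- **(A.2)** each $f_i:\mathbb R^n\to\mathbb R$ is convex;
- **(A.3)** the average $F$ is $G$-Lipschitz on the ball of radius $2D$.

A *query* $(i,x)$ returns $f_i(x)$ and one subgradient of $f_i$ at $x$. We count queries only, and call $m$ queries a *pass*. For $\varepsilon\in\,]0,1/2]$, an *$\varepsilon$-solution* is a point with $\Phi(x)-\min\Phi\le\varepsilon GD$.

### 1.2 Deterministic cutting-plane methods

One pass gives a subgradient of $F$. The centre of gravity method and its successors [3, 18, 23] therefore find an $\varepsilon$-solution in $O(n\log(1/\varepsilon))$ passes. They need no regularity, and they are optimal when $F$ is a single black box [23]. However, they make no use of the fact that $F$ is a sum.

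### 1.3 Variance reduced methods

When the $f_i$ are $L$-smooth and $\Phi$ is $\alpha$-strongly convex, SAGA [11] and Prox-SVRG [30] need $O((m+L/\alpha)\log(1/\varepsilon))$ queries. Acceleration reduces this to $O((m+\sqrt{mL/\alpha})\log(1/\varepsilon))$ [2]. Poon, Liang and Schönlieb [26] showed that, under partial smoothness and non-degeneracy, SAGA and Prox-SVRG identify a low-dimensional manifold. They then used the better constants along this manifold to accelerate the methods locally.

All these rates depend on a condition number, global or local, which can be arbitrarily large. This leaves a basic question: *can variance reduction profit from low dimension itself, whatever the conditioning?*

### 1.4 Contributions

We write $\Lambda:=\log(mn/\varepsilon)$, and $\tilde O,\tilde\Omega$ hide powers of $\Lambda$.

**High accuracy in $\tilde O(\sqrt n)$ passes.** Theorem 3.3 solves $(\mathcal P)$ with $\tilde O(m\sqrt n)+(n\Lambda)^{O(1)}$ queries. To the best of our knowledge, this is the first bound for general convex sums that beats the product $mn$ by a polynomial factor while remaining polylogarithmic in $1/\varepsilon$.

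**Acceleration.** Theorem 4.1 lowers the number of passes to $\tilde O(n^{1/3})$, at the price of an additive term $(n\Lambda/\varepsilon)^{O(1)}$.

**A matching lower bound.** Theorem 4.2 shows that $\tilde\Omega(n^{1/3})$ passes are necessary. In particular, a bound of the form $\tilde O(m+\mathrm{poly}(n))$ is impossible.

For $m\ge n^C$, with $C$ an absolute constant, the number of passes is as follows.

| Accuracy | Cutting planes | Upper bound | Lower bound |
|---|---|---|---|
| $m^{-1/C}\le\varepsilon\le n^{-1/3}$ | $\tilde O(n)$ | $\tilde O(n^{1/3})$ | $\tilde\Omega(n^{1/3})$ |
| $\varepsilon<m^{-1/C}$ | $\tilde O(n)$ | $\tilde O(n^{1/2})$ | $\tilde\Omega(n^{1/3})$ |

We do not close the gap in the second row. The exponents of the additive terms are large and have not been optimised.

#### 1.4.1 Relation to previous work

The closest upper bound is that of Dong, Jiang, Lee, Padmanabhan and Ye [13]. They use $O(\sum_i d_i\log(1/\varepsilon))$ queries when $f_i$ depends on $d_i$ coordinates, which is $O(mn\log(1/\varepsilon))$ for general terms. Lee and Sidford [17] solve linear programs in $\tilde O(\sqrt n)$ iterations, but their method reads the constraint matrix. The lower bounds of Woodworth and Srebro [29], and recent ones such as [27], allow the dimension to be as large as the construction requires. They do not determine the complexity when $n\ll m$.

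Several of our tools are borrowed:

- Representing most of the terms by a random subset goes back to Clarkson [10]. Sampling terms by their importance is used in [14, 16].
- The entropic barrier is due to Bubeck and Eldan [4], and its link with simulated annealing is in [1]. Proximal path-following is developed in [28].
- The scheme of Section 4.1 is a damped Monteiro–Svaiter method [6, 21] with a ball oracle [7]. Related ideas appear in parallel optimisation [5, 22].
- The lower bound hides each link of a chain in a random term, as Carmon, Jambulapati, Jin and Sidford [8] do for the maximum of $m$ functions.

The main new idea is to build the barrier from a random subset of the terms. Its Dikin ellipsoids turn out to be regions on which a few passes reduce all the other terms to $\mathrm{poly}(n)$ of them.

### 1.5 Mathematical background

$B$ is the closed Euclidean unit ball and $|\cdot|$ the Euclidean norm. The letter $C$ denotes absolute constants that may change from line to line. For a positive definite matrix $M$, we set $\|u\|_M:=(u^TMu)^{1/2}$.

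We use the centre of gravity method in the following form [3, Theorem 2.1]. A convex function with oscillation at most $V$ on a convex body in $\mathbb R^d$ can be minimised to within $\xi$ using $O(d\log(2+V/\xi))$ evaluations of its value and subgradient.

**Normalisation.** Rescale so that $D=1$ and $G=1/2$. With one pass, subtract from each $f_i$ its linearisation at $0$, and add the mean of these linearisations to $R$. Then $f_i\ge0$, $F(0)=0$, and $F$ is $1$-Lipschitz on $2B$. Hence $f_i\le2m$ on $2B$, so the subgradients of $f_i$ on $\frac32B$ have norm at most $4m$.

Next replace $R$ by $\bar R(x):=\min_y R(y)+|x-y|$, which is convex, $1$-Lipschitz and at most $R$. If $x\in B$ and $y$ attains this minimum, then $\Phi(y)\le\bar R(x)+F(x)$. It therefore suffices to minimise $\bar R+F$ over $B$.

In the upper bounds we work with this normalised problem. We write $R$ for $\bar R$, and $\varepsilon$ for the absolute accuracy, which differs from the original $\varepsilon$ by a factor $2$.

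**Paper organisation.** Section 2 constructs the local model used by both algorithms. Section 3 gives the high accuracy method, and Section 4 the accelerated method and the lower bound. Section 5 contains examples. The proofs of the theorems are collected in Appendix A.

## 2 Variance reduced local models

A *cloud* is a list of points $x_1,\dots,x_J\in\frac32B$. Let $c$ be its mean, and define the *Jensen gaps*
$$
\Gamma_i:=\frac1J\sum_{j=1}^Jf_i(x_j)-f_i(c)\ \ge0 .
$$
A compact convex set $U$ is *deep* in the cloud if every closed half-space that meets $U$ contains at least $J/12$ of the points. By separation, such a set lies in the convex hull of the cloud.

Given $\tau>0$ and $\delta\in\,]0,1/4[$, set $q:=\lceil12\log(m/\delta)\rceil$ and build a model of $F$ as follows.

1. Query every $f_i$ at $c$. Let $l_i$ be the resulting linearisation, and let $h_i:=f_i-l_i\ge0$.
2. Draw $q$ points of the cloud independently and uniformly. Let $b_i$ be the largest value of $h_i$ at these points.
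3. Put each $i$ in a set $I$ independently, with probability $p_i:=\min\{1,\,b_i/\tau+1/m\}$, and define
$$
\tilde F:=\frac1m\sum_{i=1}^ml_i+\frac1m\sum_{i\in I}\frac{h_i}{p_i}.
$$

This takes $q+1$ passes. The function $\tilde F$ is convex, and evaluating it costs $|I|$ queries. It is the SVRG estimator with snapshot $c$, with sampling weights measured on the cloud.

**Lemma 2.1 (Local model).** *Let $U$ be deep in the cloud, and suppose that $\sum_i\min\{1,\Gamma_i/\tau\}\le A$ for some $A\ge1$. Set $\lambda:=n\log(1+24m^3/\tau)+\log(2/\delta)$. With probability at least $1-4\delta$,*
$$
|I|\le\frac{2qA}{\delta^2}\qquad\text{and}\qquad\sup_U|\tilde F-F|\le\frac{6\tau\lambda}{m}\sqrt{\frac{qA}{\delta}} .
$$

*Proof.* Let $u_i$ maximise $h_i$ over $U$, and let $g\in\partial h_i(u_i)$. We have $h_i\ge h_i(u_i)$ on the set $\{x:\langle g,x-u_i\rangle\ge0\}$, which contains at least a twelfth of the cloud. Thus, with probability at least $1-m(11/12)^q\ge1-\delta$,
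$$
b_i\ge\max_Uh_i\quad\text{for every }i.\tag{2.1}
$$

The mean of $h_i$ over the cloud is $\Gamma_i$, so $\mathbb E\min\{1,b_i/\tau\}\le q\min\{1,\Gamma_i/\tau\}$. Hence $\mathbb E\sum_ip_i\le1+qA$. By Markov's inequality, applied twice, the bounds $\sum_ip_i\le N:=2qA/\delta$ and $|I|\le N/\delta$ hold outside an event of probability $2\delta$.

Condition on weights that satisfy (2.1) and $\sum_ip_i\le N$, and fix $x\in U$. Then
$$
m(\tilde F-F)(x)=\sum_{i:\,p_i<1}\Big(\frac{\mathbf 1_{i\in I}}{p_i}-1\Big)h_i(x).
$$
In this sum $0\le h_i(x)\le\tau p_i$. The terms are independent, centred and bounded by $\tau$, and their total variance is at most $\tau^2N$. By Bernstein's inequality, the sum exceeds $\tau\sqrt{2N\lambda}+\tau\lambda$ in absolute value with probability at most $2e^{-\lambda}$.

Each $h_i$ is $8m$-Lipschitz on $\frac32B$ and $p_i\ge1/m$, so the sum is an $8m^3$-Lipschitz function of $x$. The set $U$ has a $\tau/(8m^3)$-net with at most $(1+24m^3/\tau)^n$ points. A union bound shows that, outside a further event of probability $\delta$,
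$$
m\sup_U|\tilde F-F|\le\tau\sqrt{2N\lambda}+\tau\lambda+\tau\le4\tau\lambda\sqrt N.\qquad\square
$$

**Remark 2.2.** The hypothesis involves *truncated* Jensen gaps, so a few terms may be extremely curved on the cloud. Such terms are detected in step 2 and kept exactly. This is what allows a random subset of the terms to control all the others in the next section.

## 3 High accuracy in $\tilde O(\sqrt n)$ passes

### 3.1 A barrier built from a subsample

Let $S$ contain each index independently with probability $1/\kappa$, where $\kappa$ is a polynomial in $n\Lambda$ fixed in Appendix A.1. Write $F=F_S+F_{S^c}$ with $F_S:=\frac1m\sum_{i\in S}f_i$. For $z=(x,t)\in\mathbb R^{n+1}$, define
$$
\mathcal K:=\{z:\ |x|\le1,\ F_S(x)\le t\le3\},\qquad H(z):=t+F_{S^c}(x)+R(x).
$$
Then $\min_{\mathcal K}H=\min_B(R+F)$, and $R(x)+F(x)\le H(z)$ on $\mathcal K$. The body $\mathcal K$ contains the unit ball centred at $(0,2)$ and has diameter at most $4$. Since $0\le F_{S^c}\le2$ on $2B$, the subgradients of $H$ on $\mathcal K$ have norm at most $4$. Testing membership in $\mathcal K$ costs only $|S|$ queries.

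For $\vartheta\in\mathbb R^{n+1}$, let $\mu_\vartheta$ be the probability measure on $\mathcal K$ with density proportional to $e^{\langle\vartheta,z\rangle}$. Let $z(\vartheta)$ be its mean and $\Sigma(\vartheta)$ its covariance. We write
$$
\|\cdot\|_\vartheta:=\|\cdot\|_{\Sigma(\vartheta)},\qquad\|\cdot\|^*_\vartheta:=\|\cdot\|_{\Sigma(\vartheta)^{-1}},\qquad\nu:=n+1.
$$

The *entropic barrier* $\varphi$ is the convex conjugate of $\vartheta\mapsto\log\int_{\mathcal K}e^{\langle\vartheta,z\rangle}dz$. Its gradient is the inverse of the map $\vartheta\mapsto z(\vartheta)$. It is a $\nu$-self-concordant barrier for $\mathcal K$ [4, 9]. The standard inequalities for such a barrier and its conjugate [24, Chapter 4; 25] read as follows.

**Lemma 3.1.** *Let $\vartheta,\vartheta'\in\mathbb R^{n+1}$ and $\Delta:=z(\vartheta')-z(\vartheta)$.*

1. *$\|\vartheta\|_\vartheta\le\sqrt\nu$, and $\langle\vartheta,z-z(\vartheta)\rangle\le\nu$ for all $z\in\mathcal K$.*
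2. *If $r:=\|\vartheta'-\vartheta\|_\vartheta<1$, then $(1-r)^2\Sigma(\vartheta)\preceq\Sigma(\vartheta')\preceq(1-r)^{-2}\Sigma(\vartheta)$, and $\|\Delta-\Sigma(\vartheta)(\vartheta'-\vartheta)\|^*_\vartheta\le r^2/(1-r)$.*
3. *With $r:=\|\Delta\|^*_\vartheta$, we have $\langle\vartheta'-\vartheta,\Delta\rangle\ge r^2/(1+r)$. If $r<1$, then $\|\vartheta'-\vartheta\|_\vartheta\le r/(1-r)$.*

We access the barrier only by sampling, through the following known result.

**Lemma 3.2 (Log-concave sampling [15, 19, 20]).** *Suppose that a convex body $\mathcal K\subset\mathbb R^{\nu}$ of diameter at most $4$ contains a known unit ball. For $\delta\in\,]0,1/2]$, a point whose law is within total variation distance $\delta$ of $\mu_\vartheta$ can be generated with at most $(\nu\log(2+|\vartheta|)/\delta)^C$ membership tests.*

### 3.2 The algorithm

Set
$$
\rho:=\frac1{100},\qquad\beta_k:=\frac{\rho}{16}\Big(1+\frac\rho{\sqrt\nu}\Big)^k,
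$$
and let $K$ be the first index with $\beta_K\ge2\nu/\varepsilon$. Thus $K=O(\sqrt n\log(n/\varepsilon))$. Starting from $\vartheta_0=0$, repeat the following for $k=1,\dots,K$.

1. Draw $J$ points $w_j=(x_j,t_j)$ from $\mu_{\vartheta_{k-1}}$. Let $\hat z$ and $\hat\Sigma$ be their empirical mean and covariance, and let
$$
E:=\{z:\|z-\hat z\|_{\hat\Sigma^{-1}}\le1/20\}.
$$
2. Build the local model $\tilde F$ of $F_{S^c}$ from the cloud $x_1,\dots,x_J$, with $\tau=\tau_k$. The terms in $S$ are treated as zero.
3. Find $z_k\in E$ that minimises over $E$, to within $\rho^4$, the function
$$
\beta_k\big(t+\tilde F(x)+R(x)\big)+\langle\vartheta_{k-1},z\rangle+\tfrac12\|z-\hat z\|^2_{\hat\Sigma^{-1}}.
$$
4. Let $\vartheta_k$ be the projection, in the norm $\|\cdot\|_{\hat\Sigma}$, of $\vartheta_{k-1}+\hat\Sigma^{-1}(z_k-\hat z)$ onto $\{|\vartheta|\le4\beta_k\}$.

The output is the $x$-component of $z_K$. The values of $J$ and $\tau_k$ are given in Appendix A.1. The algorithm aborts if $\hat\Sigma$ is singular or its query budget is exceeded.

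### 3.3 Complexity

**Theorem 3.3 (High accuracy).** *Suppose that (A.1)–(A.3) hold. With probability at least $2/3$, the algorithm yields an $\varepsilon$-solution of $(\mathcal P)$ after at most*
$$
C\,m\sqrt n\,\log(n/\varepsilon)\,\log(mn\Lambda)+(n\Lambda)^C
$$
*queries.*

**Remark 3.4.**

(i) The proof rests on three observations. The central path can be followed in $\tilde O(\sqrt n)$ steps, although $H$ is non-smooth. Near the path, the terms in $S$ have a total Jensen gap of order $mn/\beta_k$, because the barrier is built from them. Since $S$ is random, the remaining terms then have small truncated Jensen gaps, and Lemma 2.1 applies.

(ii) One pass evaluates $\Phi$. Keeping the best of $O(\log(1/\delta))$ independent runs therefore raises the success probability to $1-\delta$.

(iii) Some additive term is unavoidable. Already for identical terms, the complexity is at least linear in $n$ at high accuracy [23].

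## 4 Acceleration and optimality

### 4.1 An accelerated scheme

If an additive cost polynomial in $1/\varepsilon$ is acceptable, no barrier is needed. The vertices of a small cube form a cloud in which a ball of radius $1/(4\sqrt n)$ is deep. The resulting local models can be combined with momentum. The scheme is described in Appendix A.2.

**Theorem 4.1 (Acceleration).** *Suppose that (A.1)–(A.3) hold. There is an algorithm that finds an $\varepsilon$-solution of $(\mathcal P)$, with probability at least $2/3$, after at most*
$$
C\,mn^{1/3}\log(1/\varepsilon)\log(mn\Lambda)+(n\Lambda/\varepsilon)^C
$$
*queries.*

### 4.2 No better rate

**Theorem 4.2 (Lower bound).** *Let $T\ge1$ be an integer such that*
$$
T\le\frac m2,\qquad T+1\le\frac1{2\varepsilon},\qquad C\,(T+1)^3\log m\le n,
$$
*where $C$ is a large enough absolute constant. Let $R$ be the indicator function of $B$, and let $D=G=1$. For every randomised algorithm making at most $mT/32$ queries, there are functions satisfying (A.2)–(A.3) on which it finds an $\varepsilon$-solution with probability less than $2/3$.*

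The algorithm may query arbitrary points of $\mathbb R^n$. After rescaling, the same instances give the same bound for terms that are each $1$-Lipschitz on $\mathbb R^n$, at absolute accuracy $1/(10m\sqrt{T+1})$.

Moreover, $m/4$ queries are always necessary. To see this, let one random term be $\pm mx_1$ with a random sign, and let the others vanish. Combining these bounds with Theorem 4.1 gives the following.

**Corollary 4.3.** *There is an absolute constant $C$ such that, for $m\ge n^C$ and $m^{-1/C}\le\varepsilon\le\min\{1/2,n^{-1/3}\}$, the randomised query complexity of $(\mathcal P)$ under (A.1)–(A.3) is $mn^{1/3}$ up to powers of $\log m$.*

## 5 Examples

**Example 5.1 (Ill-conditioned smooth problems).** Suppose also that the terms are $L$-smooth and $\Phi$ is $\alpha$-strongly convex. For $m\ge n^C$, Theorem 3.3 and [2] give
$$
\tilde O\big(\min\{m+\sqrt{mL/\alpha},\ m\sqrt n\}\big)
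$$
queries. Accelerated variance reduction is thus suboptimal in dimension $n$ once $L/\alpha$ is much larger than $mn$. Cutting planes show this only beyond $mn^2$.

**Example 5.2 (After identification).** For the $\ell_1$, $\ell_{1,2}$, $\ell_\infty$ and total variation regularisers, the manifold identified in [26] is a linear subspace. Let $d$ be its dimension. Once it is known, Theorem 3.3 applied within the subspace needs $\tilde O(m\sqrt d+\mathrm{poly}(d))$ queries. Neither restricted injectivity nor second derivatives are required.

**Example 5.3 (Sums of submodular functions).** Consider $m$ submodular functions on $n$ elements, with integer values in $[-M,M]$ and value $0$ at the empty set. Their Lovász extensions are convex and $2M\sqrt n$-Lipschitz, and one query costs $n$ set evaluations.

Let $R$ be the indicator function of $[0,1]^n$, and take $\varepsilon=1/(4mnM)$. An $\varepsilon$-solution is within $1/2$ of the minimum of the sum, so one of its $n+1$ level sets is an exact minimiser. Theorem 3.3 therefore minimises the sum with
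$$
O\big(mn^{3/2}\log^2(mnM)\big)+(n\log(mnM))^{O(1)}
$$
evaluations. For terms that depend on all the elements, the bounds of [13, 18] are of order $mn^2$ up to logarithms.

## 6 Conclusion

Variance reduction gives a polynomial speed-up on every convex finite sum with sufficiently many terms, with no smoothness or conditioning assumption. The optimal number of passes is $n^{1/3}$, up to logarithms, at polynomial accuracy, and $\tilde O(\sqrt n)$ passes suffice at high accuracy. It remains open whether $\tilde O(n^{1/3})$ passes also suffice at high accuracy, and how small the additive term can be made.

## A Proofs of theorems

### A.1 Proofs for Section 3

*Proof of Theorem 3.3.* We call a quantity *polynomial* if it is at most $(n\Lambda)^C$.

**Step 1: the central path.** Let $z_k^\star$ minimise $\beta_kH+\varphi$, and let $\vartheta_k^\star:=\nabla\varphi(z_k^\star)$. Then
$$
z_k^\star=z(\vartheta_k^\star),\qquad-\vartheta_k^\star\in\beta_k\,\partial H(z_k^\star).
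$$
In particular $|\vartheta_k^\star|\le4\beta_k$, and the last coordinate of $\vartheta_k^\star$ equals $-\beta_k$. Lemma 3.1(1) gives
$$
\beta_k\big(H(z_k^\star)-\min_{\mathcal K}H\big)\le\nu.\tag{A.1}
$$

Let $\Delta:=z_k^\star-z_{k-1}^\star$ and $r:=\|\Delta\|^*_{\vartheta^\star_{k-1}}$. Monotonicity of $\partial H$ gives $\langle\vartheta_k^\star-(\beta_k/\beta_{k-1})\vartheta_{k-1}^\star,\Delta\rangle\le0$. By Lemma 3.1(1) and (3),
$$
\frac{r^2}{1+r}\le\langle\vartheta_k^\star-\vartheta^\star_{k-1},\Delta\rangle\le\frac\rho{\sqrt\nu}\langle\vartheta_{k-1}^\star,\Delta\rangle\le\rho r .
$$
Hence $r\le\rho/(1-\rho)$, and
$$
\|\vartheta_k^\star-\vartheta_{k-1}^\star\|_{\vartheta_{k-1}^\star}\le\frac{\rho}{1-2\rho}.\tag{A.2}
$$

We shall prove by induction that
$$
\|\vartheta_k-\vartheta_k^\star\|_{\vartheta_k^\star}\le\rho.\tag{A.3}
$$
This holds for $k=0$, since $\mathcal K$ has diameter at most $4$ and $|\vartheta_0^\star|\le4\beta_0=\rho/4$.

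**Step 2: parameters and the subsample.** Set $\delta:=1/(100K)$ and $J:=\lceil C\nu^2/\delta^2\rceil$. By Lemma 3.2, and since $|\vartheta_{k-1}|\le4\beta_K$, a polynomial number $\kappa$ of membership tests suffices to draw $J$ points within total variation distance $\delta$ of independent samples. This defines $\kappa$, which does not depend on $S$. With probability at least $0.95$ we have $|S|\le20m/\kappa$, and then the first step of each iteration costs at most $20m$ queries.

For a number $A\ge1$, put
$$
\tau_k:=\frac{8\kappa\nu m}{\beta_kA},\qquad\lambda_k':=Jn\log\Big(1+\frac{16m^2}{\tau_k}\Big)+\log(100K).
$$
Let $q$ and $\lambda_k$ be the quantities of Lemma 2.1 for $\tau=\tau_k$. All the logarithms involved are $O(\Lambda+\log A)$. We can therefore choose a polynomial $A$ such that, for all $k\le K$,
$$
A\ge22\kappa\lambda_k'\qquad\text{and}\qquad48\kappa\nu\lambda_k\sqrt{\frac q{\delta A}}\le\rho^4.\tag{A.4}
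$$

For a cloud $X\in B^J$, let $a_i(X):=\min\{1,\Gamma_i(X)/\tau_k\}\in[0,1]$. We claim that, with probability at least $0.99$, for all $k\le K$ and all $X\in B^J$,
$$
\sum_{i=1}^ma_i(X)\le2\kappa\sum_{i\in S}a_i(X)+\frac A2.\tag{A.5}
$$

Fix $k$ and $X$, and write $a:=\sum_{i=1}^ma_i(X)$. The Chernoff bound gives
$$
\mathbb P\Big(\sum_{i\in S}a_i(X)\le\frac a{2\kappa}\Big)\le e^{-a/(8\kappa)}.
$$
Hence $a\le2\kappa\sum_{i\in S}a_i(X)+8\kappa\lambda_k'$ with probability at least $1-e^{-\lambda_k'}$.

Take a $\tau_k/(8m^2)$-net of $B$ with at most $(1+16m^2/\tau_k)^n$ points. Apply a union bound over $k$ and over all clouds formed from this net; the total failure probability is at most $0.01$. Rounding an arbitrary cloud to the net changes each $a_i$ by at most $1/m$, because $f_i$ is $4m$-Lipschitz. So (A.5) holds with $8\kappa\lambda_k'+2\kappa+1$ in place of $A/2$, and the claim follows from (A.4).

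Since (A.5) holds for all clouds, it applies to those produced by the algorithm, although they depend on $S$. From now on we assume (A.5) and $|S|\le20m/\kappa$.

**Step 3: the cloud.** Suppose that (A.3) holds at $k-1$. Abbreviate
$$
\vartheta:=\vartheta_{k-1},\quad\Sigma:=\Sigma(\vartheta),\quad\beta:=\beta_k,\quad\vartheta^\star:=\vartheta_k^\star,\quad z^\star:=z_k^\star,\quad u:=\vartheta^\star-\vartheta.
$$
By (A.2), (A.3) and Lemma 3.1(2), we have $\|u\|_\vartheta\le3\rho$.

Outside an event of probability $\delta$, the $w_j$ can be coupled with independent samples of $\mu_\vartheta$. We use two standard facts:

- A log-concave random variable $Y$ with mean $0$ and variance $1$ has density at most $1$, and satisfies $\mathbb P(Y\ge0)\ge1/\mathrm e$ and $\mathbb EY^4\le C$ [20, Section 5].
- For $J$ independent samples in $\mathbb R^\nu$, the expected largest error of the empirical measure over all half-spaces is at most $C\sqrt{\nu/J}$ [12].

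In coordinates where $\mu_\vartheta$ is isotropic, the empirical mean has mean square error $\nu/J$. The empirical second moment matrix has mean square Frobenius error at most $C\nu^2/J$. By Markov's inequality and the choice of $J$, outside a further event of probability $\delta$,
$$
\|\hat z-z(\vartheta)\|_\vartheta^*\le\rho^2,\qquad(1-\rho)\Sigma\preceq\hat\Sigma\preceq(1+\rho)\Sigma,\tag{A.6}
$$
and the empirical measure of every half-space is within $0.1$ of its $\mu_\vartheta$-measure.

Every $z\in E$ then satisfies $\|z-z(\vartheta)\|_\vartheta^*\le0.051$. A half-space meeting $E$ thus has $\mu_\vartheta$-measure at least $1/\mathrm e-0.051$, and contains more than $J/12$ of the $w_j$. Consequently $E\subset\mathcal K$, and the projection $U$ of $E$ onto the $x$-space is deep in the cloud $x_1,\dots,x_J$.

Define $e:=z^\star-\hat z-\hat\Sigma u$. By Lemma 3.1(2) and (A.6),
$$
\|e\|_\vartheta^*\le\|z^\star-z(\vartheta)-\Sigma u\|^*_\vartheta+\|z(\vartheta)-\hat z\|^*_\vartheta+\|(\Sigma-\hat\Sigma)u\|^*_\vartheta\le\frac{9\rho^2}{1-3\rho}+\rho^2+3\rho^2 .
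$$
Hence $\|e\|_{\hat\Sigma^{-1}}\le15\rho^2$. It follows that $\|z^\star-\hat z\|_{\hat\Sigma^{-1}}\le15\rho^2+\|u\|_{\hat\Sigma}\le1/20$, that is, $z^\star\in E$.

**Step 4: the model is accurate.** Write $\hat z=(c,\hat t)$. The point $z':=(c,F_S(c))$ lies in $\mathcal K$. Since $F_S(x_j)\le t_j$ and the last coordinate of $\vartheta^\star$ is $-\beta$,
$$
\frac\beta m\sum_{i\in S}\Gamma_i\le\beta\big(\hat t-F_S(c)\big)=\langle\vartheta^\star,z'-z^\star\rangle+\langle\vartheta^\star,z^\star-\hat z\rangle\le\nu+\sqrt\nu\le2\nu.
$$
Here we used Lemma 3.1(1) and $\|z^\star-\hat z\|^*_{\vartheta^\star}\le1$.

It follows that $\sum_{i\in S}a_i\le2\nu m/(\beta\tau_k)=A/(4\kappa)$. Then (A.5) gives $\sum_{i=1}^ma_i\le A$. By Lemma 2.1 and (A.4), outside an event of probability $4\delta$, the size $|I|$ is polynomial and
$$
\beta\sup_U|\tilde F-F_{S^c}|\le48\kappa\nu\lambda_k\sqrt{\frac q{\delta A}}\le\rho^4.
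$$

**Step 5: the update.** Let
$$
Q(z):=\beta H(z)+\langle\vartheta,z\rangle+\tfrac12\|z-\hat z\|^2_{\hat\Sigma^{-1}}.
$$
By Step 4 and $z^\star\in E$, we have $Q(z_k)\le Q(z^\star)+3\rho^4$. The function $Q$ is $1$-strongly convex for $\|\cdot\|_{\hat\Sigma^{-1}}$, and
$$
\hat\Sigma^{-1}e=-\vartheta^\star+\vartheta+\hat\Sigma^{-1}(z^\star-\hat z)\in\partial Q(z^\star).
$$
Thus $s:=\|z_k-z^\star\|_{\hat\Sigma^{-1}}$ satisfies $s^2/2-15\rho^2s\le3\rho^4$, and so $s\le33\rho^2$. Moreover,
$$
\vartheta+\hat\Sigma^{-1}(z_k-\hat z)-\vartheta^\star=\hat\Sigma^{-1}(z_k-z^\star+e).
$$
The projection in step 4 of the algorithm does not increase the $\|\cdot\|_{\hat\Sigma}$-distance to $\vartheta^\star$, because $|\vartheta^\star|\le4\beta$. Therefore $\|\vartheta_k-\vartheta^\star\|_{\hat\Sigma}\le48\rho^2$. By (A.6) and Lemma 3.1(2),
$$
\|\vartheta_k-\vartheta^\star\|_{\vartheta^\star}\le\frac{48\rho^2}{\sqrt{1-\rho}\,(1-3\rho)}\le\rho,
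$$
which is (A.3) at $k$.

**Step 6: accuracy and cost.** At $k=K$, the inequality $Q(z_K)\le Q(z^\star)+3\rho^4$ gives
$$
\beta_K\big(H(z_K)-H(z^\star)\big)\le\|\vartheta\|_\vartheta\,\|z^\star-z_K\|_\vartheta^*+\tfrac1{800}+3\rho^4\le\nu .
$$
With (A.1), we obtain $H(z_K)-\min_{\mathcal K}H\le2\nu/\beta_K\le\varepsilon$. Since $z_K\in\mathcal K$, its $x$-component solves the normalised problem to accuracy $\varepsilon$.

The total failure probability is at most $0.05+0.01+6K\delta<1/3$. Each iteration spends at most $20m$ queries on sampling and $(q+1)m$ on the model. The centre of gravity method solves the subproblem with $O(n\Lambda)$ evaluations of $\tilde F$, each of polynomial cost. As $q=O(\log(mn\Lambda))$, multiplying by $K$ gives the stated bound. $\square$

### A.2 Proofs for Section 4

*Proof of Theorem 4.1.* Let $f:=R+F$, which is $2$-Lipschitz on $B$. Let $x^\star$ minimise $f$ over $B$, and let $f^\star:=f(x^\star)$. Set
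$$
r:=\frac1{4\sqrt n},\qquad a:=\frac{n^{-1/3}}2,\qquad s:=\frac ra=\frac{n^{-1/6}}2,
$$
$$
K:=\lceil800n^{1/3}\rceil+\lceil2n^{1/3}\log(4/\varepsilon)\rceil+1,\qquad\zeta:=\frac\varepsilon{24K}\le\frac s{10},\qquad\xi:=\frac{\zeta^2\varepsilon}{48}.
$$

**Step 1: local models.** For $y\in B$, take as cloud the points $y+e/(2\sqrt n)$ with $e\in\{\pm1\}^n$. Only $q$ of them are ever queried. For a unit vector $w$ and uniform $e$, the variable $\langle w,e\rangle$ is symmetric, with variance $1$ and fourth moment at most $3$. The Paley–Zygmund inequality gives
$$
\mathbb P\big(\langle w,e\rangle\ge1/2\big)\ge\frac3{32}>\frac1{12}.
$$
Hence the ball $y+rB$ is deep in the cloud.

Since $F$ is $1$-Lipschitz, $\sum_i\Gamma_i\le m/2$. Apply Lemma 2.1 with $\delta=1/(100K)$, $\tau=m/A$ and a large enough $A=(n\Lambda/\varepsilon)^C$. With probability at least $1-4\delta$, we obtain a model with $|I|\le(n\Lambda/\varepsilon)^C$ and error at most $\xi$ on $y+rB$. We assume that this succeeds in each of the first $K$ iterations, which has probability at least $0.96$.

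**Step 2: one iteration.** The state is $(x,v,W)$, starting from $(0,0,1)$. We stop as soon as $W\ge4/\varepsilon$. Otherwise, set $W':=W/(1-a)\le8/\varepsilon$, build the model at $y:=(1-a)x+av$, and consider
$$
g(u):=W'f\big((1-a)x+au\big)\qquad\text{on}\quad V:=B\cap(v+sB).
$$
This function is $W'$-Lipschitz, and the model approximates it on $V$ to within $W'\xi$.

For $\theta\in\,]0,1]$, let $v_\theta$ minimise $\theta g+\frac12|\cdot-v|^2$ over $V$. Using the model and the centre of gravity method, we can find $\tilde v_\theta\in V$ whose objective value is within $3W'\xi\le\zeta^2/2$ of the minimum. By strong convexity, $|\tilde v_\theta-v_\theta|\le\zeta$.

Choose the largest $\theta\in\{1,\frac12,\frac14,\dots\}$ for which $|\tilde v_\theta-v|\le s/2$. Since $|v_\theta-v|\le\theta W'$, this takes $O(\log(n/\varepsilon))$ trials. With $x':=(1-a)x+a\tilde v_\theta$, the new state is
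$$
W^+:=(1-\theta)W+\theta W',\qquad x^+:=\frac{(1-\theta)Wx+\theta W'x'}{W^+},\qquad v^+:=\tilde v_\theta .
$$

**Step 3: the potential.** Let $\mathcal E:=W(f(x)-f^\star)+\frac12|v-x^\star|^2$, which is initially at most $3$. Since $|v_\theta-v|<s$, the point $v_\theta$ minimises its objective over all of $B$. Strong convexity gives
$$
\theta g(v_\theta)+\tfrac12|v_\theta-v|^2+\tfrac12|v_\theta-x^\star|^2\le\theta g(x^\star)+\tfrac12|v-x^\star|^2 .
$$
By convexity, $g(x^\star)\le Wf(x)+(W'-W)f^\star$. Replacing $v_\theta$ by $\tilde v_\theta$ in the first and third terms on the left costs at most $W'\zeta+2\zeta\le3W'\zeta\le1/K$. Therefore
$$
\theta W'\big(f(x')-f^\star\big)+\tfrac12|v^+-x^\star|^2\le\theta W\big(f(x)-f^\star\big)+\tfrac12|v-x^\star|^2-\tfrac12|v_\theta-v|^2+\tfrac1K .
$$
Add $(1-\theta)W(f(x)-f^\star)$ to both sides and use the convexity of $f$. This gives
$$
\mathcal E^+\le\mathcal E-\tfrac12|v_\theta-v|^2+\tfrac1K.
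$$
During the first $K$ iterations we thus have $\mathcal E\le4$, and the terms $\frac12|v_\theta-v|^2$ sum to at most $4$.

**Step 4: counting iterations.** Suppose that $\theta<1$. Then $|v_{2\theta}-v|>s/2-\zeta$. The length of a proximal step divided by its step-size is non-increasing in the step-size, so
$$
|v_\theta-v|\ge\tfrac12|v_{2\theta}-v|\ge s/5.
$$
This can happen at most $200/s^2=800n^{1/3}$ times.

When $\theta=1$, the weight $W$ is multiplied by at least $e^a$, and $W$ never decreases. Hence the method stops within $K$ iterations, with $f(x)-f^\star\le4/W\le\varepsilon$. Each iteration costs $q+1$ passes and $(n\Lambda/\varepsilon)^C$ further queries. $\square$

*Proof of Theorem 4.2.*

**Step 1: the instances.** Let $v_0,\dots,v_T$ be a uniformly random orthonormal family. Independently, let $\sigma(1),\dots,\sigma(T)$ be uniformly random distinct indices in $\{1,\dots,m\}$. Set
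$$
y_j(x):=\langle v_j,x\rangle,\qquad\eta:=\tfrac12(T+1)^{-3/2},\qquad w:=\frac m{\sqrt{T+1}},\qquad M(x):=4\max\{|x|-2,0\}.
$$
Call $y_{j-1}-y_j-\eta$ the $j$-th *link*, and define
$$
f_{\sigma(j)}:=w\max\{y_{j-1}-y_j-\eta,\ M\}-\frac wm\,y_0,\qquad f_i:=wM-\frac wm\,y_0\quad\text{for all other }i.
$$
The oracle returns the subgradient of least norm. Each term is convex and $5w$-Lipschitz. On $2B$,
$$
F=\frac1{\sqrt{T+1}}\Big(-y_0+\sum_{j=1}^T\max\{y_{j-1}-y_j-\eta,0\}\Big).
$$
Every subgradient of the bracket is a combination of the $v_j$ with coefficients in $[-1,1]$. So $F$ is $1$-Lipschitz on $2B$.

At the unit vector $(T+1)^{-1/2}\sum_jv_j$, we have $F=-1/(T+1)$. If $x\in B$ and $y_T(x)\le\eta/4$, the bracket is at least $-y_T(x)-T\eta>-(T+1)\eta$. Then $F(x)>-1/(2(T+1))$, and $x$ is not an $\varepsilon$-solution.

**Step 2: an idealised game.** By conditioning on its random seed, we may assume that the algorithm is deterministic. We run it against a modified oracle with stages $p=0,\dots,T$. In stage $p$, the oracle answers according to the instance in which only links $1,\dots,p$ are present. When the index $\sigma(p+1)$ is queried, the oracle first moves to stage $p+1$ and then answers.

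Given the past at the start of a stage $p<T$, the index $\sigma(p+1)$ is uniform among $m-p\ge m/2$ values. So the stage ends within $m/4$ queries with probability at most $1/2$. Call such a stage *short*. The expected number of short stages is at most $T/2$.

Reaching stage $T$ within $mT/32$ queries requires more than $7T/8$ short stages. By Markov's inequality, this has probability at most $4/7$.

**Step 3: comparison with the true oracle.** Treat the output as one more query point. Let $x$ be a query point chosen in a stage $p<j$ of the idealised game. It is determined by $\sigma$ and $v_0,\dots,v_{j-1}$. Given these, $v_j$ is uniform on the unit sphere of a subspace of dimension at least $n/2$. If $|x|\le4$, concentration on the sphere gives
$$
\mathbb P\big(|y_j(x)|>\eta/4\big)\le2\exp(-n\eta^2/1024).
$$
There are at most $mT^2$ pairs of a query and an index $j$. By the assumption on $n$, with probability at least $19/20$ none of these events occurs.

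In that case the two oracles give the same answers. Indeed, consider a query $x$ made in stage $p$. Only links $j\ge p+2$ can cause a difference.

- If $|x|\le4$, such a link is at most $\eta/2-\eta<0\le M(x)$.
- If $|x|>4$, it is at most $2|x|<M(x)$.

In both cases the link is inactive near $x$.

Therefore, with probability at least $1-4/7-1/20>1/3$, the true run coincides with the idealised one, ends before stage $T$, and outputs a point that is outside $B$ or satisfies $y_T\le\eta/4$. By Step 1, this point is not an $\varepsilon$-solution. Averaging over the instances gives a fixed instance with the same failure bound. $\square$
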